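\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ob}{\breve{\mathcal{O}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
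\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Bloch--Kato bound for twisted Asai representations]{The Bloch--Kato bound for twisted Asai representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a regular algebraic conjugate self-dual cuspidal representation of $\GL_n$ over a CM field, for any $n\geq 3$. We consider twists of its critical Asai representation by even characters of finite order. Under a large image hypothesis and local hypotheses away from $p$, we prove that the order of the $p$-adic Selmer group of the trace zero part divides the normalised Asai $L$-value at $s=1$. The prime $p$ need not be ordinary, and no Euler system is used. If some auxiliary twisted $L$-values are non-zero modulo $p$, we obtain the exact order predicted by Bloch and Kato.
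\end{abstract}

\maketitle

\section{Introduction}
Herbrand's theorem says that if $k$ is even with $2\le k\le p-3$, and the $\ov\epsilon^{1-k}$-part of the $p$-class group of $\bfQ(\mu_p)$ is non-trivial, then $p$ divides the Bernoulli number $B_k$. Ribet proved the converse. The two proofs have little in common. A congruence of modular forms produces an element of the class group, whereas the upper bound comes from the factorisation of Gauss sums. For other motives the role of the Gauss sums is usually played by an Euler system.

Berger \cite{Ber18} extended the Galois-theoretic part of Ribet's argument to the Asai representations of a CM field $K/K^+$ in any dimension. He showed that oddness forces the resulting class to lie in the Selmer group of the Asai representation that is critical. The subject of this paper is the direction of Herbrand.

Let $\pi$ be a regular algebraic conjugate self-dual cuspidal (RACSDC) representation of $\GL_n(\bfA_K)$ with $p$-adic Galois representation $\rho$, and let $\psi$ be a totally even character of $G_{K^+}$ of finite order. The value $L(1,\pi,\As^{(-1)^n}\otimes\psi)$ is critical. The Bloch--Kato conjecture, in the form of \cite[Conjecture 6.1]{Ber18}, relates it to a Selmer group $\Sel_\Sigma(\psi)$. In general rank the following is known.

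\begin{thm}[\cite{All16}, \cite{NT23}]\label{NT}
Let $\pi$ be RACSDC, let $p>2(n+1)$ be unramified in $K$, and suppose that the image of $\ov\rho$ contains $\SL_n(\bfF_p)$. Then the adjoint Selmer group $\Sel_\Sigma(1)$ is finite.
\end{thm}

The hypotheses in these papers are weaker, and \cite{AHTW26} treats representations that are not polarized. By base change $\Sel_\Sigma(\psi)$ is finite too, but this gives no bound in terms of the $L$-value. For $n=2$ such bounds are due to Diamond, Flach and Guo \cite{DFG04} when $\psi=1$, and to Loeffler and Zerbes \cite{LZ19}, \cite{LZ23}, by Euler systems, for twists. Urban \cite{Urb21} and Tilouine and Urban \cite{TU22} approach the twists for $n=2$ through congruences between forms that are base changes and forms that are not. Ricoul \cite{Ric26} does so for quadratic twists when $n=3$. For congruences attached to the untwisted value in any rank see \cite{BR17}. Base change to the field cut out by $\psi$ has two defects. It only sees the product over all powers of $\psi$, and it requires an integral comparison of periods.

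Our main result, Theorem \ref{main}, is the inequality
$$\len \Sel^0_\Sigma(\psi)\ \le\ \ord_\varpi\frac{L^\Sigma(1,\pi,\As^{(-1)^n}\otimes\psi)}{L^\Sigma(1,\pi,\As^{(-1)^n})}+\len\Sel_\Sigma(1)$$
for every $n\ge3$. Here $\Sel^0_\Sigma(\psi)$ is the trace zero part of $\Sel_\Sigma(\psi)$. The complement is dual to part of a ray class group. The right hand side is the valuation of the twisted $L$-value divided by the period for which the conjecture holds at $\psi=1$. The prime $p$ has to avoid a finite set depending only on $K$ and the weight of $\pi$, and the hypotheses (H1)--(H3) of section \ref{BK} must hold. In particular $\rho$ has large image and the order of $\psi$ is prime to $np$. No ordinarity is assumed. We know of no earlier bound for these twisted Selmer groups by their $L$-values in general rank. In Corollary \ref{exact} we prove equality, provided that some auxiliary twisted values are non-zero modulo $p$.

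Here is the idea. In section \ref{analytic} we show that the normalised $L$-values are the values of an element $\cL$ of a Galois deformation ring. The Selmer group is described by a square matrix over that ring, with determinant $\cF$. Base change (section \ref{basechange}) shows that $\cL$ divides $\cF$ times several unwanted factors. This is the opposite of the divisibility we want. Suppose that the residual Selmer group has dimension $s$. In section \ref{bound} we raise the level at $s$ suitable primes and patch. The result is a regular local ring with a point $x$ of characteristic zero at which the unwanted factors do not vanish, and near which $\cL$ and $\cF$ agree up to a unit. The primes are chosen so that $\cF$ has multiplicity $s$ both at $x$ and at the closed point. Hence every component of $\{\cF=0\}$ passes through $x$, and $\cF$ divides $\cL$.

The choice of primes combines those of Kolyvagin and of Ramakrishna \cite{Ram02}. The use of level raising to bound Selmer groups goes back to Bertolini and Darmon \cite{BD05}. The two pairings of section \ref{analytic} are modelled on \cite{GHL16} and on \cite{Gha99}, \cite{LW20}, and the proof of Lemma \ref{arch} on \cite{JZ87}.

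\section{Notation}
Let $n\geq3$. Let $K$ be a CM field containing an imaginary quadratic field, of discriminant $D$. Put $F=K^+$ and $d=[F:\bfQ]$, and let $\eta$ be the quadratic character of $K/F$. An \emph{even character} is a character of $G_F$ of finite order that is trivial on all complex conjugations. We write $\Frob_v$ for a \emph{geometric} Frobenius element, and normalise $L$-functions and class field theory accordingly. Thus $\epsilon(\Frob_v)=q_v^{-1}$ for the $p$-adic cyclotomic character $\epsilon$.

Fix an isomorphism $\ov\bfQ_p\cong\bfC$. Let $E/\bfQ_p$ be a sufficiently large finite extension, with integers $\Oo$, uniformizer $\varpi$ and residue field $k$. Lengths are taken over $\Oo$, and $\ord\varpi=1$. Let $\Ob\subset\bfC_p$ be the completion of the maximal unramified extension of $\Oo$. For a finite $\Oo$-algebra $R$ put $\breve R=R\otimes_\Oo\Ob$. We write $a\sim b$ if $a$ and $b$ differ by a unit.

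\section{Asai $L$-function and the Bloch--Kato conjecture}\label{BK}
Let $\pi$ be a RACSDC representation of $\GL_n(\bfA_K)$ and $\rho:G_K\to\GL_n(\Oo)$ its Galois representation, so that $\rho^c\cong\rho^\vee\epsilon^{1-n}$. We always assume that $p>5n^2$, that $p$ is unramified in $K$, and that the Hodge--Tate weights of $\rho$ lie in an interval of length less than $(p-2)/2$. We also assume that $\ov\rho$ is absolutely irreducible.

By the sign theorem of Bella\"{\i}che and Chenevier \cite{BC11}, $\rho$ extends to a homomorphism $r:G_F\to\mathcal G_n(\Oo)$ with multiplier $\epsilon^{1-n}\eta^n$, where $\mathcal G_n$ is the group of \cite{CHT08}. We have
$$\ad r=\ad^0r\oplus\eta\cong\As^{(-1)^n}(\rho)\otimes\epsilon^{n-1},$$
and the fixed space of each complex conjugation has rank $n(n-1)/2$. This is the critical sign of \cite{Ber18}.

Let $\Sigma$ be a finite set of finite places of $F$, none above $p$. It is always assumed to contain the places above which $\pi$ or $K/\bfQ$ ramifies. For an even character $\chi$ unramified outside $\Sigma$ put
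$$L^\Sigma(\pi,\chi)=L^\Sigma(1,\pi,\As^{(-1)^n}\otimes\chi),\qquad
\Sel_\Sigma(\chi)=H^1_\Sigma(F,\ad r\otimes\chi^{-1}\otimes E/\Oo).$$
The factors at $\Sigma$ and at infinity are omitted from the $L$-function. Selmer classes are unrestricted at $\Sigma$ and lie in $H^1_f$ elsewhere. Define $\Sel^0_\Sigma(\chi)$ in the same way with $\ad^0r$.

The function $L(s,\pi\times\pi^\vee)$ is the product of the two Asai $L$-functions, and its pole at $s=1$ belongs to the one of sign $(-1)^{n-1}$ (see \cite{GHL16}). By \cite{Sha81}, $L^\Sigma(\pi,\chi)$ is finite and non-zero if $\chi=1$ or $\chi^n\neq1$.

The Bloch--Kato conjecture \cite{BK90} predicts that $\ord(L^\Sigma(\pi,\chi)/\Omega_\chi)$ is the length of $\Sel_\Sigma(\chi)$, where $\Omega_\chi$ is an integrally normalised Deligne period. The quotient $\Omega_\chi/\Omega_1$ is a power of a Gauss sum, which is a $p$-adic unit. We therefore put
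$$\ell_\Sigma(\chi)=\ord\frac{L^\Sigma(\pi,\chi)}{L^\Sigma(\pi,1)}+\len\Sel_\Sigma(1),$$
and arrive at a statement that does not refer to a motive.

\begin{conj}\label{conj}
We have $\len\Sel_\Sigma(\chi)=\ell_\Sigma(\chi)$.
\end{conj}

If the Bloch--Kato conjecture holds for the trivial character, then Conjecture \ref{conj} is equivalent to the Bloch--Kato conjecture for $\chi$. We will study it for an even character $\psi$, unramified outside $\Sigma$, under the following hypotheses.
\begin{enumerate}[(H1)]
\item The order $m$ of $\psi$ is greater than $1$ and prime to $np$.
\item There is a subfield $k_0\subset k$ containing the $m$-th roots of unity such that $\rho(G_K)\supset\SL_n(W(k_0))$ and $\ov\rho(G_K)\subset k^\times\GL_n(k_0)$.
\item For each $v\in\Sigma$ we have $H^0(F_v,\ad\ov r\otimes\psi\epsilon)=0$, and $r|_{G_{F_v}}$ lies on an irreducible component of the local lifting ring that is formally smooth over $\Oo$.
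\end{enumerate}

\begin{rem}
The second condition in (H3) holds if $H^0(F_v,\ad\ov r\otimes\epsilon)=0$, or if $\pi$ and $K/F$ are unramified at $v$. It also holds at the Steinberg places considered in section \ref{bound}. From now on (H1) and (H2) are in force. Hypothesis (H3) is not used before section \ref{bound}.
\end{rem}

\section{Deformation rings and Selmer groups}\label{galois}
A \emph{Taylor--Wiles set} is a finite set $Q$ of places $v\notin\Sigma$ which split in $K$, satisfy $q_v\equiv1\bmod p$, and at which $\ov\rho$ has distinct Frobenius eigenvalues in $k$. We fix a place of $K$ above each $v$ and an ordering of the eigenvalues. Let $\Delta_v$ be the maximal $p$-quotient of $(k(v)^\times)^n$, where $k(v)$ is the residue field. Put $\Delta_Q=\prod_{v\in Q}\Delta_v$ and $\Lambda_Q=\Oo[\Delta_Q]$.

In sections \ref{galois}--\ref{basechange} every even character has order prime to $p$, is unramified outside $\Sigma$, and is trivial on $G_{F_v}$ for all $v\in Q$.

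Let $R=R_{\Sigma,Q}$ be the universal ring for deformations of $\ov r$ that have the multiplier of $r$, are Fontaine--Laffaille above $p$, and are unramified at all other places outside $\Sigma\cup Q$. At $v\in Q$ the universal deformation $r_R$ is a sum of characters, whose restrictions to inertia make $R$ a $\Lambda_Q$-algebra.

For an $R$-module $M$ of finite length let $C_\chi(M)$ be the Selmer complex of $\ad r_R\otimes\chi^{-1}\otimes_RM$ with the following local conditions.
\begin{itemize}
\item At $v\in\Sigma$ we take all cochains.
\item At $v\mid p$ we take the $0$-cochains and the $1$-cocycles with class in $H^1_f$.
\item At $v\in Q$ we take the unramified cochains with values in the diagonal matrices.
\end{itemize}
This complex is exact in $M$. At $p$ this is because $H^0$ and $H^1_f$ are the kernel and cokernel of $1-\varphi$ on the Fontaine--Laffaille module \cite[\S4]{BK90}. The modules $\ad\ov r\otimes\chi^{-1}$ and $\ad\ov r\otimes\chi\epsilon$ have no invariants, so $C_\chi(k)$ has cohomology only in degrees $1$ and $2$. Its Euler characteristic is zero, since the places above $p$ contribute $dn(n-1)/2$ and, by oddness, the infinite places contribute the opposite amount.

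Hence there is a square matrix $D_\chi$ over $R$ such that $H^1(C_\chi(M))$ and $H^2(C_\chi(M))$ are the kernel and cokernel of $D_\chi$ on a power of $M$. We take $D_\chi$ with entries in the maximal ideal and put $\cF_\chi=\det D_\chi$. Define $D^0_\chi$ and $\cF^0_\chi$ likewise with $\ad^0$. Then $\cF_\chi\sim\cF^0_\chi\cdot a$ for a non-zero $a\in\Oo$ independent of $Q$, by class field theory.

The Selmer group for $\chi=1$ is $\Hom_R(\Omega_{R/\Lambda_Q},M)$. So $\cF_1$ generates the Fitting ideal of $\Omega_{R/\Lambda_Q}$. At the point $R\to\Oo$ given by $\pi$ we have
\begin{equation}\label{special}
\ord\cF_\chi(\pi)=\len\Sel_\Sigma(\chi),\qquad\ord\cF^0_\chi(\pi)=\len\Sel^0_\Sigma(\chi).
\end{equation}
These lengths are finite, by Theorem \ref{NT} applied to a base change of $\pi$.

Let $\Pi_{\Sigma,Q}$ be the set of RACSDC representations $\pi'$ that are unramified outside $\Sigma\cup Q$, satisfy $\pi'_\infty\cong\pi_\infty$, and have residual representation $\ov\rho$. The next proposition collects known results.

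\begin{prop}\label{rings}
\begin{enumerate}
\item There is a presentation
$$R=\Lambda_Q[[y_1,\dots,y_t]]/(f_1,\dots,f_t),$$
where $t$ is the dimension of the relative tangent space. The same holds for the quotient of $R$ defined by choosing a formally smooth component of the local lifting ring at each place of $\Sigma$.
\item The ring $R$ is reduced and finite flat over $\Lambda_Q$. Its $\ov\bfQ_p$-points correspond bijectively to the elements of $\Pi_{\Sigma,Q}$.
\end{enumerate}
\end{prop}

\begin{proof}
The local lifting rings are formally smooth over $\Oo$ at $p$ (\cite[\S2.4.1]{CHT08}, \cite{LTXZZ}) and over $\Oo[\Delta_v]$ at $v\in Q$. The chosen components at $\Sigma$ have relative dimension $n^2$ \cite{BG19}. So (1) follows from obstruction theory and the Euler characteristic computed above.

The $\ov\bfQ_p$-points are automorphic by \cite[Theorem 4.2.1]{BLGGT14}. The ring is finite over $\Oo$ by Theorems 2.3.2 and 4.4.1 of that paper, applied after a soluble base change (cf.\ \cite[\S5]{BG19}). With (1) this gives flatness. By Theorem \ref{NT} the tangent spaces of $R[1/p]$ vanish, so $R$ is reduced.
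\end{proof}

For $v\notin\Sigma\cup Q$ not above $p$ put
$$\cP_v(\chi)=\det\big(1-q_v^{-1}\Frob_v\mid\ad r_R\otimes\chi\big)\in R_{\Sigma,Q}.$$
Relaxing the condition at $v$ changes the Selmer complex by the two-term complex $1-\Frob_v$ on $\ad r_R\otimes\chi^{-1}\epsilon^{-1}$. Since $\ad r_R$ is self-dual, under the map $R_{\Sigma\cup\{v\},Q}\to R_{\Sigma,Q}$ we get
\begin{equation}\label{eulerF}
\cF_\chi^{\Sigma\cup\{v\}}\sim\cP_v(\chi)\,\cF^\Sigma_\chi .
\end{equation}
The same holds for $\cF^0_\chi$ with the Euler factor of $\ad^0$.

\section{Integrality of Asai $L$-values}\label{analytic}

\begin{prop}\label{integral}
There is a non-zero algebraic number $c$, depending only on $K$ and $\pi_\infty$, with the following property. For all $p$, $\Sigma$, $Q$ as above, every even $\chi$ with $\chi^n\ne1$, and every $t\in R_{\Sigma,Q}$,
$$\theta_\chi(t):=\frac{c}{\#\Delta_Q}\sum_{\pi'\in\Pi_{\Sigma,Q}}t(\pi')\,\frac{L^\Sigma(\pi',\chi)}{L^\Sigma(\pi',1)}\in\Ob .$$
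\end{prop}

We will write $\theta_\chi(t)$ as a pairing of integral cohomology classes. In this section $G=\GL_n$, $N$ is the upper triangular unipotent subgroup, and $P$ is the stabiliser of the row vector $e_n=(0,\dots,0,1)$.

\subsection{Two cohomology classes}
For a neat compact open subgroup $U\subset G(\bfA_K^\infty)$ put $U_F=U\cap G(\bfA_F^\infty)$ and
\begin{align*}
Y_U&=G(K)\backslash G(\bfA_K)/\bfR_{>0}\,\mathrm U(n)^d\,U,\\
Y'_U&=G(F)\backslash G(\bfA_F)/\bfR_{>0}\,\mathrm{SO}(n)^d\,U_F.
\end{align*}
These are oriented manifolds, and $Y'_U\to Y_U$ is proper of codimension $b=dn(n-1)/2$. We have $\dim Y'_U=b+dn-1$.

Let $V$ be the algebraic representation for which $\pi_\infty\otimes V$ has cohomology. As $\pi$ is conjugate self-dual, $V$ restricts on $G(F)$ to $\mathrm{End}(V_0)$ for an algebraic representation $V_0$. A stable lattice in $V_0$ gives a lattice in $V$ for which the identity and the trace are integral. Pushing forward the section $\eta^{n-1}(\det)\cdot\mathrm{id}$ from $Y'_U$ gives an integral class $z_U\in H^b(Y_U,V)$.

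Over $Y'_U\times\bfR_{>0}=G(F)\backslash G(\bfA_F)/\mathrm{SO}(n)^dU_F$ there is a flat oriented vector bundle with fibre $F_\infty^n$. It has a natural metric, and so a Mathai--Quillen Thom form \cite{MQ86}. The pullback of this form along a flat section $x$ is $\varphi(g_\infty^{-1}x)$, where $\varphi$ is a Schwartz function with values in forms of degree $dn$.

Let $\Phi$ be a $U_F$-invariant Schwartz function on the row vectors over $\bfA_F^\infty$, with $\Phi(0)=\hat\Phi(0)=0$. By Poisson summation
\begin{equation}\label{theta}
\sum_{x\in F^n}\hat\Phi(g_f^{-1}x)\,\varphi(g_\infty^{-1}x)=|\det g|\sum_{y\in F^n}\Phi(yg_f)\,\check\varphi(yg_\infty),
\end{equation}
where $\check\varphi$ is the inverse Fourier transform. This closed form decays rapidly at both ends of $\bfR_{>0}$. Its integral along $\bfR_{>0}$ is a closed $(dn-1)$-form $\Eis(\Phi)$ on $Y'_U$ of moderate growth. The construction is that of \cite{BCG20}.

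\begin{lemma}\label{eis}
If $\hat\Phi$ has algebraic values, the class of $\Eis(\Phi)$ is algebraic. If moreover its values lie in $\Ob$ and its factor at $p$ is the characteristic function of $\Oo_{F,p}^n$, the class comes from $H^{dn-1}(Y'_U,\Ob)$.
\end{lemma}

\begin{proof}
Divide the vector bundle by a lattice of periods of $\hat\Phi$. Then $\hat\Phi$ becomes a cycle $\alpha$ of torsion points on a torus bundle. It has degree zero and avoids the zero section. In the second case the points have order prime to $p$.

The topological polylogarithm \cite[\S1]{BKL18} gives a class of degree $dn-1$ on the complement of $\alpha$, with the required coefficients and with residue $\alpha$. It is fixed by the trace for multiplication by any integer $a>1$ that fixes the support of $\alpha$ pointwise. Over $\bfC$ these properties characterise the class, because in degree $dn-1$ the eigenvalues of the trace on the cohomology of the whole bundle are positive powers of $a$.

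Replace $x$ by $x+w$ in the argument of $\varphi$ in \eqref{theta}, with $w$ in the torus, and integrate along $\bfR_{>0}$. The Thom form has fibre integral $1$, so up to sign and $w\mapsto-w$ the result is a closed form with residue $\alpha$. The trace only rescales the variable in $\bfR_{>0}$, so it fixes this form. Now restrict to $w=0$.
\end{proof}

For $\phi\in H^b_c(Y_U,V)$ and $U$ small enough put
$$\Xi_U(\phi)=\int_{Y'_U}\tr(\phi)\wedge\Eis(\Phi)\cdot\eta^n\chi(\det).$$
This also applies to closed forms of rapid decay, and so to cuspidal classes \cite{Bor81}.

\subsection{The spectral expansion}
Let $\mathbf e(x)=\mathbf e_\bfQ(\tr_{K/\bfQ}(x/\sqrt D))$, where $\mathbf e_\bfQ$ is the standard character of $\bfA_\bfQ/\bfQ$. It is trivial on $\bfA_F$. For cuspidal $\pi'$, realise $\pi'_v$ and its contragredient in their Whittaker models for $\mathbf e$ and $\mathbf e^{-1}$. Using the measures given by the standard gauge forms and self-dual measures, put
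\begin{align*}
\langle W,W'\rangle_v&=\int_{N(K_v)\backslash P(K_v)}WW',\qquad
\beta_v(W')=\int_{N(F_v)\backslash P(F_v)}W'\,\eta^{n-1}(\det),\\
Z_v(W,\Phi_v)&=\int_{N(F_v)\backslash G(F_v)}W(g)\,\Phi_v(e_ng)\,\eta^n\chi(\det g)\,|\det g|\,dg .
\end{align*}
These converge, as $\pi'_v$ is unitary and generic. Let $S$ be a finite set outside which all data are unramified. We use three classical factorisations (\cite{Fli88}, \cite[\S3]{Zha14}), each up to a constant depending only on $K$ and $n$.
\begin{itemize}
\item The Petersson pairing is $\mathrm{Res}_{s=1}L^S(s,\pi'\times\pi'^\vee)\prod\langle\ ,\ \rangle_v$.
\item The $\eta^{n-1}$-period over $G(\bfA_F)$ is $\mathrm{Res}_{s=1}L^S(s,\pi'^\vee,\As^{(-1)^{n-1}})\prod\beta_v$. It vanishes unless $\pi'$ is conjugate self-dual.
\item The integral of a cusp form against $\eta^n\chi(\det)$ times the right hand side of \eqref{theta} is $L^S(\pi',\chi)\prod Z_v$.
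\end{itemize}
The products run over $S$ and the infinite places.

The only generic unitary representation with cohomology in $V$ is $\pi_\infty$. Its cohomology is one-dimensional in degree $b$ and in the complementary degree \cite{Clo90}. So the $\pi'$-part of $H^b(Y_U,V)$ is a copy of $(\pi'_f)^U$. The $\pi'$-component $z_U^{\pi'}$ of $z_U$ is the vector that represents the period under Poincar\'e duality.

Let $T=\bigotimes_{v\in S}T_v$ be a finite combination of right translations that maps level $U$ to level $U'$. For conjugate self-dual $\pi'$ the three factorisations give
\begin{equation}\label{spectral}
\Xi_{U'}(Tz_U^{\pi'})=c\,\frac{L^S(\pi',\chi)}{L^S(\pi',1)}\prod_{v\in S}I_v,\qquad
I_v=\frac{\vol(U_v)\,Z_v(T_vz_v,\Phi_v)}{\vol(U_{F,v})\vol(U'_{F,v})}.
\end{equation}
Here $z_v\in(\pi'_v)^{U_v}$ is defined by $\langle z_v,W'\rangle_v=\beta_v(W')$ for all $U_v$-invariant $W'$. The complex number $c$ collects the global constants and the archimedean integrals. It depends only on $K$ and $\pi_\infty$, because $\chi$ is even.

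\begin{lemma}\label{arch}
The constant $c$ is non-zero and algebraic.
\end{lemma}

\begin{proof}
We take $\chi=1$ and evaluate one pairing geometrically. The map $g\mapsto\bar g^{-1}g$ identifies $G(F)\backslash G(K)$ with $\{s:s\bar s=1\}$, on which $G(F)$ acts by conjugation. Let $f=\bigotimes f_v$ be a smooth function on $G(\bfA_K^\infty)$ with algebraic values, which transforms by $\eta^{n-1}(\det)$ under $G(\bfA_F^\infty)$ on the left and has compact support modulo that group. Choose a $G(F_\infty)$-equivariant Thom form for the symmetric space of $G(F_\infty)$ inside that of $G(K_\infty)$, supported within bounded distance of it. Multiply it by $f\cdot\mathrm{id}$ and sum over $G(F)\backslash G(K)$. This gives a closed form $\Omega_f$ of uniform moderate growth, which represents a combination of translates of the classes $z_U$.

At a split place $v_1$ we view $f_{v_1}$ as a function on $G(F_{v_1})$, and take it to be a supercuspidal matrix coefficient cut off to $\{|\det|=1\}$. Then $\Omega_f$ is cuspidal. So it decays rapidly, and differs from its harmonic projection by the differential of a form of rapid decay. By \eqref{spectral}, $\Xi(\Omega_f)$ is $c$ times a finite sum of products of local factors. These are algebraic, since the $\pi'_v$ are defined over $\ov\bfQ$ \cite{Clo90} and the local integrals are values of rational functions with algebraic coefficients. It suffices to make $\Xi(\Omega_f)$ a non-zero algebraic number.

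By weak approximation choose $\gamma\in G(K)$ so that $s_0=\bar\gamma^{-1}\gamma$ has three properties. It is elliptic regular at $v_1$, with non-zero orbital integral for $f_{v_1}$. At each infinite place it is $G(\bfR)$-conjugate to a regular diagonal unitary matrix. Finally, $\tr(s_0\mid V_0)\ne0$. The centraliser of $s_0$ in $G(F)$ is then $L^\times$ for a totally real field $L$ of degree $n$ over $F$. The real symmetric space meets its translate by $\gamma$ transversally along the flat of $L_\infty^\times$. Indeed, a real positive definite matrix stays real under conjugation by $\mathrm{diag}(e^{i\theta_j})$, with the $e^{2i\theta_j}$ distinct, only if it is diagonal, and the dimensions are complementary to this intersection.

The elements $s$ that contribute to $\Omega_f|_{Y'_U}$ have characteristic polynomials in a compact adelic set, so only finitely many polynomials occur. Shrinking the support of $f$ around $\gamma$ at one more place leaves only the $G(F)$-class of $s_0$. Unfolding and using the Thom property, we find that $\Xi(\Omega_f)$ is a non-zero algebraic multiple of the finite sum
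\begin{equation}\label{orbital}
\int_{(\bfA_L^\infty)^\times\backslash G(\bfA_F^\infty)}f(\gamma g)\,\eta^n(\det g)\,\lambda(g\Phi)\,dg .
\end{equation}
Here $(g\Phi)(y)=|\det g|\Phi(yg)$, and $\lambda(\Phi)$ is the integral of $\Eis(\Phi)$ against $\eta_L=\eta\circ N_{L/F}$ over the compact cycle attached to $L$. It is algebraic by Lemma \ref{eis}.

On the flat the bundle is an orthogonal sum of flat lines, so $\varphi$ restricts to a multiple of $\prod_jx_je^{-\pi x_j^2}$. This is odd in each variable, as is $\eta_L$. Therefore $\lambda$ is a Tate integral at $s=1$. It is a non-zero multiple of $L^S(1,\eta_L)\prod_{v\in S}\lambda_v$, where $\lambda_v(\Phi_v)=\int_{L_v}\Phi_v\,\eta_L$. So \eqref{orbital} is a product of local integrals.

At $v_1$ the functional $\lambda_{v_1}$ is $G(F_{v_1})$-invariant, and we get the chosen orbital integral. At a place where $\eta_L$ is non-trivial we choose $\Phi_v$ with $\Phi_v(0)=\hat\Phi_v(0)=0$ and $\lambda_v(\Phi_v)\neq0$. At this and the remaining bad places we take $\lambda_v(\Phi_v)\ne0$ and $f_v$ supported so close to $G(F_v)\gamma$ that the integrand is constant on its support. At all other places the integrand is supported on $L_v^\times G(\Oo_{F_v})$. Hence \eqref{orbital} is non-zero.
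\end{proof}

\subsection{Choice of test data}
\begin{proof}[Proof of Proposition \ref{integral}]
Take $S=\Sigma\cup Q$ and unramified data elsewhere, in particular at $p$. Localise the cohomology at the maximal ideal of the Hecke algebra attached to $\ov\rho$. Since $\ov\rho$ is absolutely irreducible, compactly supported and ordinary cohomology then agree integrally \cite[Theorem 4.2]{NT16}, and are cuspidal in characteristic zero \cite[Theorem 2.4.10]{ACC23}. This is where the imaginary quadratic subfield is needed. Only members of the finite set $\Pi_{\Sigma,Q}$ contribute to the localisation of $z_U$.

The ring $R_{\Sigma,Q}$ is generated by traces of Frobenius elements, so $\pi'\mapsto t(\pi')$ is given by an integral Hecke operator. By Lemma \ref{eis} and \eqref{spectral}, it remains to find integral $T$ and $\hat\Phi$ for which the product of the local factors is $1/\#\Delta_Q$ times a unit of $\Ob$ independent of $\pi'$.

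\emph{Places $v\in Q$.} Write $\pi'_v=\sigma\otimes\sigma^\vee$. The functional $\beta_v$ is a $G(F_v)$-invariant pairing of the two factors, and $\langle\ ,\ \rangle_v$ is the product of two copies of it. Let $\Phi_v$ be the characteristic function of $\Oo_{F_v}^n$. Since $\chi_v=1$, the functional $Z_v(\cdot,\Phi_v)$ is again this pairing.

Let $I$ be the Iwahori subgroup and $I_1$ the kernel of $I\to\Delta_v$. Let $U_v=U'_v$ be the group of pairs in $I\times I$ with the same image in $\Delta_v$. Then $U_{F,v}=I$, the quotient of volumes in $I_v$ is $1/\#\Delta_v$, and $z_v$ is the identity endomorphism of $\sigma^{I_1}$. The representation $\sigma$ is a tame principal series with residually distinct parameters. Let $T_v$ be the idempotent, in the operators $[I_1aI_1]$ on the first factor with $a$ dominant, that belongs to the chosen ordering of eigenvalues. It has rank one on $\sigma^{I_1}$. So $I_v=\tr(T_v)/\#\Delta_v=1/\#\Delta_v$.

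\emph{Places $v\in\Sigma$.} We use Howe's vectors. Let $l$ be the residue characteristic, $\mathfrak c$ the largest fractional ideal of $K_v$ on which $\mathbf e$ is trivial, and $\mathfrak a$ a sufficiently deep ideal. Consider the pro-$l$ group
$$J=\{g\in P(K_v):g_{ij}-\delta_{ij}\in\mathfrak a^{1+2(i-j)}\mathfrak c^{j-i}\}$$
with its character $\mathbf e(\sum_ig_{i,i+1})$. Let $T_v$ be the corresponding idempotent, which is integral over $\Ob$.

On $P(K_v)$, a Whittaker function in the image of $T_v$ is supported on $N(K_v)J$. To see this, let $g\in\GL_{n-1}(K_v)$ lie in the support. Equivariance under the last column of $J$ forces the last row of $g$ to be that of an element of $J\cap\GL_{n-1}$, and we conclude by induction. The Kirillov model is faithful and contains the functions of compact support modulo $N$. So $T_v\pi'_v$ is a line, spanned by a function $W_0$ with $W_0(1)=1$ whose restriction to $P(K_v)$ does not depend on $\pi'$.

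Choose a small pro-$l$ group $U_v$ that fixes $W_0$ for every $\pi'\in\Pi_{\Sigma,Q}$. Then $T_vz_v=W_0\cdot\beta_v(\ov W_0)/\langle W_0,\ov W_0\rangle_v$. Let $\Phi_v$ be the multiple with integral $1$ of the characteristic function of a very small neighbourhood $e_n+\varpi_v^M\Oo_{F_v}^n$ of $e_n$. The values of $\hat\Phi_v$ are $0$ or roots of unity of $l$-power order. Take $U'_v$ small enough. As $\mathbf e$ is trivial on $F_v$, each of $\beta_v(\ov W_0)$, $\langle W_0,\ov W_0\rangle_v$ and $Z_v(W_0,\Phi_v)$ is the volume of an orbit of a pro-$l$ group. So $I_v$ is a power of $\sqrt l$ independent of $\pi'$.

We now have $\Phi(0)=0$, but not yet $\hat\Phi(0)=0$. The character $\omega=(\eta^n\chi)^n$ is non-trivial of order prime to $p$. Choose a finite idele $z$, trivial at $p$, with $\omega(z)\ne1$, and replace $\hat\Phi(x)$ by $\hat\Phi(x)-\hat\Phi(z^{-1}x)$. The central character of $\pi'$ is trivial on $\bfA_F^\times$, since $\pi'$ has a non-zero period. So this multiplies \eqref{spectral} by the unit $1-\omega(z)^{-1}$.
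\end{proof}

\begin{cor}\label{Lelement}
If $\chi^n\neq1$, there is an element $\cL_\chi\in\breve R_{\Sigma,Q}$ such that
$$\cL_\chi(\pi')=c\,\cF_1(\pi')\,\frac{L^\Sigma(\pi',\chi)}{L^\Sigma(\pi',1)}\qquad\text{for all }\pi'\in\Pi_{\Sigma,Q}.$$
We have $\ord\cL_\chi(\pi)=\ell_\Sigma(\chi)+\ord c$. For $v$ as in \eqref{eulerF}, we have in $\breve R_{\Sigma,Q}$
\begin{equation}\label{eulerL}
\cL_\chi^{\Sigma\cup\{v\}}\sim\cP_v(\chi)\,\cL_\chi^\Sigma .
\end{equation}
\end{cor}

\begin{proof}
The map $\Theta_\chi(t)=\sum_{g\in\Delta_Q}\theta_\chi(tg^{-1})[g]$ from $R$ to $\breve\Lambda_Q$ is $\Lambda_Q$-linear. Its value at a character of $\Delta_Q$ is the sum of $c\,t(\pi')L^\Sigma(\pi',\chi)/L^\Sigma(\pi',1)$ over the points $\pi'$ above that character.

By Proposition \ref{rings} and a theorem of Tate \cite[Appendix]{MR70}, the $R$-module $\Hom_{\Lambda_Q}(R,\Lambda_Q)$ is free on one generator $\mathrm{res}$, and the trace is $\det(\partial f_i/\partial y_j)\cdot\mathrm{res}$. This determinant generates the Fitting ideal of $\Omega_{R/\Lambda_Q}$, so we may assume that it equals $\cF_1$. Define $\cL_\chi$ by $\Theta_\chi=\cL_\chi\cdot\mathrm{res}$. The interpolation formula follows, and \eqref{special} gives the valuation. Relation \eqref{eulerL} follows from the interpolation formula and \eqref{eulerF} for the trivial character, because $R$ is reduced and flat.
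\end{proof}

\section{Relating $L$-values and Selmer groups by base change}\label{basechange}
Let $F'/F$ be the totally real cyclic extension cut out by $\psi$. Let $c'$ be the constant of Proposition \ref{integral} for $K'=KF'$ and the base change of $\pi$. Let $\xi$ be an even character, of order prime to $np$, that is not a power of $\psi$. In the products below $\chi$ runs through the powers of $\psi$.

\begin{prop}\label{bc}
There is an element $\cL'\in\breve R_{\Sigma,Q}$ such that
$$\cL'\prod_{\chi\ne1}\cL_\chi=\frac{c'}{c}\prod_{\chi\ne1}\cF_\chi\prod_\chi\cL_{\xi\chi}.$$
\end{prop}

\begin{proof}
The group $\SL_n(W(k_0))$ is perfect, so (H2) holds over $K'$. The places of $Q$ split in $F'$. Let $R'$ and $\Lambda'$ be the rings of section \ref{galois} for $F'$ and the places above $\Sigma$ and $Q$. Put $B=R'\otimes_{\Lambda'}\Lambda_Q$. The group $C=\Gal(F'/F)$ acts on $B$, and restriction of deformations gives a map $B\to R$.

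Since $p\nmid m$, a $C$-invariant deformation over $F'$ extends uniquely to a deformation of $\ov r$. The extension satisfies the local conditions, because $F'/F$ is unramified outside $\Sigma$. So $R=B/I$, where $I$ is generated by the elements $\gamma b-b$ with $\gamma\in C$. It follows that $I/I^2$ has no $C$-invariants, and that the invariants of $B/I^2$ map isomorphically onto $R$. Hence $I/I^2$ is the sum of the non-trivial isotypic parts of $\Omega_{B/\Lambda_Q}\otimes_BR$.

By Shapiro's lemma these parts are presented by the transposes of the matrices $D_\chi$ with $\chi\ne1$. The Fitting ideal of $I$ annihilates $I$ and maps onto that of $I/I^2$. So there is $t\in B$ with $tI=0$ whose image in $R$ is $\prod_{\chi\ne1}\cF_\chi$.

Now take the functional $\Theta_\xi$ over $F'$ and extend scalars to get $\Theta':B\to\breve\Lambda_Q$. The functional $b\mapsto\Theta'(tb)$ factors through $R$, so it equals $\cL'\cdot\mathrm{res}$ for some $\cL'\in\breve R$. The element $t$ vanishes at the points of $B$ that are not points of $R$. The points of $R$ are the base changes of the $\pi'\in\Pi_{\Sigma,Q}$, and their Asai $L$-functions factor. Therefore
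$$\cL'(\pi')=c'\,\cF_1(\pi')\,t(\pi')\prod_\chi\frac{L^\Sigma(\pi',\xi\chi)}{L^\Sigma(\pi',\chi)}.$$
By Corollary \ref{Lelement} the asserted identity holds at every $\pi'$, and hence in $\breve R[1/p]$.
\end{proof}

\section{Upper bounds for critical Selmer groups}\label{bound}

\begin{thm}\label{main}
Let $K$ be a CM field containing an imaginary quadratic field, and let $\pi$ be a RACSDC representation of $\GL_n(\bfA_K)$ with $n\ge3$. Let $p$ lie outside a finite set of primes that depends only on $K$ and $\pi_\infty$. Let $\psi$ be an even character, assume that $\pi$ and $\psi$ are unramified above $p$, and assume \textup{(H1)--(H3)}. Then
$$\len\Sel^0_\Sigma(\psi)\le\ell_\Sigma(\psi).$$
\end{thm}

The finite set consists of the primes excluded at the start of section \ref{BK} and those above which $c$ is not a unit. For the proof fix an even character $\xi$, unramified above $p$, of prime order $m'\nmid mnp$. Let $\cN\subset G_K$ be the common kernel of $\ad\rho$, $\epsilon$, $\psi$ and $\xi$. It is normal in $G_F$.

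\begin{lemma}\label{sigma}
\begin{enumerate}
\item The modules $\ad^0\ov r\otimes\psi^{-1}$, $\ad^0\ov r\otimes\psi\epsilon$ and $\ad^0\ov r$ are absolutely irreducible and pairwise non-isomorphic. For the first two, and for $\ad\ov r\otimes\epsilon$, restriction of $H^1$ from $G_F$ to $\cN$ is injective. For $\ad^0\ov r$ its kernel is finite.
\item There is $\sigma\in G_K$ with the following properties. The value $a=\psi(\sigma)$ has order $m$, and $\xi(\sigma)\ne1$. With $q=\epsilon(\sigma)^{-1}$, the eigenvalues of $\rho(\sigma)$ are proportional to
$$(\alpha_1,\dots,\alpha_n)=(1,q^{-1},a^{-1},\alpha_4,\dots,\alpha_n),$$
where $q,\alpha_4,\dots,\alpha_n$ are multiplicatively independent. Modulo $\varpi$ the $\alpha_i$ are distinct, $\alpha_i/\alpha_j\equiv q$ only for $(i,j)=(1,2)$, and $\alpha_i/\alpha_j\equiv a/q$ only for $(i,j)=(2,3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the projective image of $\rho$ and put $Z=\bfZ_p^\times\times\mu_m\times\mu_{m'}$. The subgroup $G_K/\cN\subset\Gamma\times Z$ surjects onto both factors. It contains the image of $\SL_n(W(k_0))\times1$. It meets $1\times Z$ in a subgroup $Z_0$ for which $Z/Z_0$ is an abelian quotient of $\Gamma$.

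This quotient is finite, because $\Gamma$ is Zariski dense in $\mathrm{PGL}_n$ and so has semisimple Lie algebra. Its prime-to-$p$ part is killed by $n$, by (H2). Thus $Z_0$ contains $\mu_m\times\mu_{m'}$, the $n$-th powers in $\mu_{p-1}$, and an open subgroup of $1+p\bfZ_p$.

The central subgroup $Z_0$ acts on the modules in (1) through $\ov\psi^{-1}$, $\ov{\psi\epsilon}$, $1$ and $\ov\epsilon$, and these characters of $Z_0$ are distinct. Now (1) follows from Sah's lemma, inflation--restriction, and the fact that $G_F/\cN$ is topologically finitely generated.

For (2) choose $q\in Z_0\cap\bfZ_p^\times$ and $\alpha_4,\dots,\alpha_n\in\bfZ_p^\times$ among the $n$-th powers. Since $a$ is also an $n$-th power, any such choice is realised by some $\sigma$. The conditions modulo $\varpi$ on $\alpha_1,\alpha_2,\alpha_3$ are $q^2\not\equiv1,a,a^2$ and $q\not\equiv a^{-1},a^2$. They exclude at most $8$ residues of $q$. Each further $\alpha_j$ has to avoid at most $5(n-1)$ residues. There are at least $5n$ $n$-th powers in $\bfF_p^\times$, so a choice is possible. A small perturbation gives multiplicative independence.
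\end{proof}

\subsection{Steinberg places}\label{steinberg}
Let $v\notin\Sigma$ be a place of $F$, prime to $p$ and split in $K$, whose Frobenius has the same images as $\sigma$ under $\ad\ov\rho$, $\ov\epsilon$ and $\psi$. Let $e_{ij}$ denote the matrix units. Every lift of $\ov\rho|_{G_{F_v}}$ is tame. In a suitable basis, a Frobenius lift acts by $\mathrm{diag}(\alpha_{v,1},\dots,\alpha_{v,n})$ and a generator of tame inertia acts by $1+\nu_ve_{21}$. Put
$$h_v=\alpha_{v,1}/\alpha_{v,2}-q_v,\qquad u_v=\alpha_{v,1}/\alpha_{v,3}-a .$$
The only relation is $h_v\nu_v=0$. So the lifting ring has two formally smooth components, the unramified one $\nu_v=0$ and the Steinberg one $h_v=0$ (see \cite[\S2.4.7]{CHT08}). On the unramified component
\begin{equation}\label{Pv}
\cP_v(\chi)=\prod_{i,j}\big(1-\chi(\Frob_v)\,q_v^{-1}\alpha_{v,j}/\alpha_{v,i}\big).
\end{equation}
For $\chi=\psi$ only the factor $(i,j)=(2,3)$ is a non-unit. Thus $\cP_v(\psi)\sim u_v$ modulo $h_v$, and the same is true of the Euler factor of $\ad^0$.

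Now consider a Steinberg lift over a ring $A$. The entries $(1,3)$ and $(2,3)$ define a quotient $M_v$ of rank two of the local module $\ad^0\otimes\psi^{-1}$. The generator of inertia fixes $e_{23}$ and sends $e_{13}$ to $e_{13}+\nu_ve_{23}$. Frobenius acts on $e_{13}$ by $1+u_v/a$ and on $e_{23}$ by $q_v^{-1}(1+u_v/a)$. We need two facts.
\begin{enumerate}[(a)]
\item We have $H^2(F_v,M_v)=A/(\nu_v,u_v)$. Indeed, by local duality this group is the module of coinvariants of $M_v(-1)$.
\item If $u_v=0$ in $A$, then every cocycle $\kappa$ with values in $M_v$ satisfies $\nu_v\,\kappa(\Frob_v)_{13}=0$. Indeed, $M_v$ is then an extension of $A$ by $A(1)$ whose class is $\nu_v$ times the Kummer class of a uniformizer, up to a unit. The homomorphism $\kappa_{13}$ is unramified because $q_v\not\equiv1$, and its cup product with the extension class vanishes.
\end{enumerate}

\subsection{Proof of Theorem \ref{main}}
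Let $H$ be the Selmer group of $\ad^0\ov r\otimes\psi^{-1}$, and let $H^*\subset H^1(F,\ad^0\ov r\otimes\psi\epsilon)$ be the dual Selmer group. By (H3) and the Greenberg--Wiles formula they have the same dimension $s$. They do not depend on the Taylor--Wiles set.

\emph{Step 1: choice of primes.} For each $N\ge1$ choose a Taylor--Wiles set $Q_N$, of cardinality independent of $N$, such that $q_v\equiv1\bmod p^N$ and $\psi$, $\xi$ are trivial at each $v\in Q_N$. Let $B_N$ be the quotient of $R_{\Sigma,Q_N}$ given by the components in (H3). By Lemma \ref{sigma}(1) and the usual argument \cite[\S2.5]{CHT08}, we can arrange that the dual Selmer group of this deformation problem vanishes. The tangent space of $B_N$ over $\Oo$ then has dimension $g=n\#Q_N$.

The projection of this tangent space to $H^1(F,k(\eta))$ has dimension at most $\#Q_N+O(1)$. So, if $\#Q_N$ is large, it contains a subspace $H'\subset H^1(F,\ad^0\ov r)$ of dimension $2s$ that restricts injectively to $\cN$.

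We claim that there are $\tau_1,\dots,\tau_s\in\cN\sigma$ for which the following three maps are isomorphisms, where matrix entries refer to an eigenbasis of $\ov\rho(\sigma)$:
\begin{align}
H&\to k^s,&\kappa&\mapsto(\kappa(\tau_j)_{13})_j,\label{iso1}\\
H^*&\to k^s,&\kappa&\mapsto(\kappa(\tau_j)_{32})_j,\label{iso2}\\
H'&\to k^{2s},&\kappa&\mapsto(\kappa(\tau_j)_{11}-\kappa(\tau_j)_{22},\ \kappa(\tau_j)_{11}-\kappa(\tau_j)_{33})_j.\label{iso3}
\end{align}
Evaluation gives a homomorphism from $\cN$ to $\mathcal W=\Hom_k(H\oplus H^*\oplus H',\mathfrak{sl}_n(k))$. The $k$-span of its image is a $G_F$-submodule, and by Lemma \ref{sigma}(1) it is all of $\mathcal W$. Write $\tau_j=\gamma_j\sigma$, so that $\kappa(\tau_j)=\kappa(\gamma_j)+\kappa(\sigma)$. The product of the three determinants is then a non-zero polynomial on $\mathcal W^s$, of degree at most $4<p$ in each factor. It cannot vanish identically on the $\bfF_p$-span of a $k$-basis. This proves the claim.

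By the Chebotarev density theorem choose a set $T_N=\{v_1,\dots,v_s\}$ of further places, split in $K$, with $\Frob_{v_j}$ close to $\tau_j$. We require that they agree under $\psi$, $\xi$ and the cocycles above, and modulo $\varpi^N$ under $\rho$ and $\epsilon$. Write $h_j,u_j,\nu_j$ for the functions of section \ref{steinberg} at $v_j$. Let $A_N$ be the quotient of $R_{\Sigma\cup T_N,Q_N}$ given by the components in (H3) and the Steinberg components at $T_N$. Then
\begin{equation}\label{cross}
A_N/(\nu_1,\dots,\nu_s)=B_N/(h_1,\dots,h_s).
\end{equation}
By \eqref{iso3} the $2s$ elements $h_j,u_j$ are linearly independent in the cotangent space of $B_N$.

\emph{Step 2: patching.} Fix a non-principal ultrafilter, as in \cite[\S9]{Sch18}. Let $A$ be the inverse limit over $e$ of the ultraproducts of the rings $\breve A_N/\fm^e$. Define $B$ from $\breve B_N$, and $\Oo^*$ from $\Ob$, in the same way. Then $\Oo^*$ is a complete discrete valuation ring with uniformizer $\varpi$. The numbers of generators are bounded, so $A$ and $B$ are complete Noetherian local $\Oo^*$-algebras. Any sequence of elements has a limit, which we denote by the same letter, and identities pass to the limit.

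The rings $\breve\Lambda_{Q_N}$ patch to a power series ring in $g$ variables. By Proposition \ref{rings}(1), $A$ and $B$ have dimension at least $g+1$. Since $B$ has $g$ generators, it is a power series ring in $g$ variables over $\Oo^*$, and the $h_j,u_j$ are part of a system of coordinates. By \eqref{cross} the ring $A$ also has $g$ generators. So $A$ is a power series ring over $\Oo^*$, and the $\nu_j,u_j$ are part of a system of coordinates. Let $\fm$ be its maximal ideal.

The representation $\pi$ gives a point $x:B\to\Oo^*$. At this point the limit of $q_{v_j}$ is $q$ and the ratios of eigenvalues are those of $\rho(\sigma)$. So $h_j(x)=u_j(x)=0$, and $x$ is also a point of $A$. Its kernel $\fp\subset A$ contains all the $\nu_j$ and $u_j$.

Let $\cF,\cL\in B$ be the limits of $\cF^0_\psi$ and $\cL_\psi$ at level $\Sigma$. Let $\cF^+,\cL^+\in A$ be their limits at level $\Sigma\cup T_N$. By \eqref{eulerF}, \eqref{eulerL} and section \ref{steinberg}, we have in the domain $A/(\nu_1,\dots,\nu_s)$
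\begin{equation}\label{restrict}
\cF^+\sim u_1\cdots u_s\,\cF,\qquad\cL^+\sim u_1\cdots u_s\,\cL .
\end{equation}
Both $\cF(x)$ and $\cL(x)$ are non-zero. Their valuations are $\len\Sel^0_\Sigma(\psi)$ and $\ell_\Sigma(\psi)$.

\emph{Step 3: $\cF^+\sim\cL^+$ in $A_\fp$.} Let $\Sigma_1$ be the union of $\Sigma$ and the places where $\xi$ ramifies. Apply Proposition \ref{bc} at level $(\Sigma_1\cup T_N,Q_N)$, map to $\breve A_N$, and pass to the limit. The constant $c'/c$ does not depend on $N$.

We evaluate the factors on the right hand side at $x$, using \eqref{eulerF} and \eqref{eulerL}. The factor belonging to a character $\chi'$ becomes a unit times its non-zero value at $\pi$ in level $\Sigma_1$, multiplied by the $s$-th power of
$$\prod_{i,j}\big(1-\chi'(\sigma)q^{-1}\alpha_j/\alpha_i\big).$$
By multiplicative independence this product vanishes only if $\chi'(\sigma)\in\{1,a\}$. That does not happen for $\chi'=\xi\chi$, nor for a power of $\psi$ other than $1$ and $\psi$. So all factors except $\cF_\psi$ are units in $A_\fp$.

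The scalar part of $\cF_\psi$ is also a unit there, as $a\not\equiv q$. So are the Euler factors at $\Sigma_1\setminus\Sigma$, because $\pi$ is unitary and generic. Hence $\cF^+=w\cL^+$ with $w\in A_\fp$. Reduce modulo the $\nu_j$ and cancel $u_1\cdots u_s$ by \eqref{restrict}. Since $\cF(x)\neq0$, we get $w(x)\ne0$.

\emph{Step 4: $\cF^+\in\fp^s$.} The cokernel of $D^0_\psi$ over $A_N$ is the $H^2$ of the Selmer complex. It surjects onto the sum of the local groups $H^2$ at $T_N$, by Poitou--Tate duality and because $\ad^0\ov r\otimes\psi\epsilon$ has no invariants. By (a) it therefore surjects onto $\bigoplus_jA_N/(\nu_j,u_j)$. Taking Fitting ideals and passing to the limit gives $\cF^+\in\prod_j(\nu_j,u_j)\subset\fp^s$.

\emph{Step 5: $\cF^+\notin\fm^{s+1}$.} The unramified cohomology of $\ad^0\ov r\otimes\psi\epsilon$ at $v_j$ is the line given by the entry $(3,2)$. So \eqref{iso2} and Poitou--Tate duality show that relaxing the conditions at $T_N$ does not enlarge $H$. Hence $D^0_\psi$ at level $\Sigma\cup T_N$ is an $s\times s$ matrix, with entries in the maximal ideal.

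By Step 2, for all $N$ in a set belonging to the ultrafilter there is a homomorphism $A_N\to k[\varepsilon]$ with $\nu_j\mapsto\varepsilon$ and $u_j\mapsto0$ for every $j$. Write the image of $D^0_\psi$ as $\varepsilon D'$, with $D'$ a matrix over $k$. The kernel of $D'$ consists of the classes $\kappa\in H$ that lift to Selmer classes over $k[\varepsilon]$. By (b) such a class has $\kappa(\tau_j)_{13}=0$ for all $j$, so it is zero by \eqref{iso1}. Thus $\det D'\ne0$. But $\det D'$ is the value at our tangent vector of the homogeneous part of degree $s$ of the determinant. In the limit this part is a non-zero element of $\fm^s/\fm^{s+1}$, since $A$ is regular.

\emph{Step 6: conclusion.} The ring $A$ is factorial. Write $\cF^+=\mathcal G\mathcal H$, where every prime factor of $\mathcal G$ lies in $\fp$ and $\mathcal H\notin\fp$. By Step 3, $\mathcal G$ divides $\cL^+$ in $A$. The ideal $\fp$ is generated by part of a regular system of parameters, so $\fp^s$ is primary. By Step 4 we get $\mathcal G\in\fp^s\subset\fm^s$. Step 5 now shows that $\mathcal H$ is a unit.

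So $\cF^+$ divides $\cL^+$ in $A$. By \eqref{restrict}, $\cF$ divides $\cL$ in $A/(\nu_1,\dots,\nu_s)$. Evaluating at $x$ gives $\len\Sel^0_\Sigma(\psi)\le\ell_\Sigma(\psi)$. \qed

\begin{rem}\label{scalar}
If $p$ does not divide the class number of $K'$, then class field theory and (H3) give $\Sel_\Sigma(\psi)=\Sel^0_\Sigma(\psi)$. Theorem \ref{main} then contains an analogue of Herbrand's theorem: if $\Sel_\Sigma(\psi)\ne0$, then $\ell_\Sigma(\psi)>0$. In particular, an odd polarized representation with reduction $\ov\rho\oplus(\ov\rho\otimes\psi)$ that satisfies the assumptions of \cite[Theorem 7.1]{Ber18} for $\Psi=\epsilon^{n-1}\psi^{-1}$ can exist only if $\varpi$ divides the normalised $L$-value.
\end{rem}

\section{The Bloch--Kato formula}
Proposition \ref{bc} also gives a bound in the direction of Ribet. As before, $\chi$ runs through the powers of $\psi$.

\begin{cor}\label{exact}
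Let $K$, $\pi$ and $\psi$ be as in Theorem \ref{main}, but assume only \textup{(H1)} and \textup{(H2)}. Let $p$ lie outside a finite set depending only on $K$, $\pi_\infty$ and $\psi$. Let $\xi$ be an even character of order prime to $np$, unramified above $p$, that is not a power of $\psi$. Let $\Sigma_1\supset\Sigma$ contain the places where $\xi$ ramifies.
\begin{enumerate}
\item We have
$$\sum_{\chi\ne1}\ell_\Sigma(\chi)\le\sum_{\chi\ne1}\len\Sel_\Sigma(\chi)+\sum_\chi\ell_{\Sigma_1}(\xi\chi).$$
\item Suppose that \textup{(H3)} holds for every $\chi\ne1$ in place of $\psi$, and that $\ell_{\Sigma_1}(\xi\chi)=0$ for every $\chi$. Then Conjecture \ref{conj} holds for every power of $\psi$.
\end{enumerate}
\end{cor}

\begin{proof}
Exclude in addition the primes above which $c'$ is not a unit and those that divide the class number of $K'$. Evaluate Proposition \ref{bc} at $\pi$, with level $\Sigma_1$ and $Q=\emptyset$. Since $\cL'(\pi)$ is integral, this gives (1) with $\Sigma_1$ in place of $\Sigma$. By \eqref{eulerF} and \eqref{eulerL}, the difference $\ell_\Sigma(\chi)-\len\Sel_\Sigma(\chi)$ does not change when $\Sigma$ is enlarged. This proves (1).

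In case (2) these differences have sum at most zero, by (1). Each of them is non-negative, by Theorem \ref{main} and Remark \ref{scalar}. So they all vanish.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The condition $\ell_{\Sigma_1}(\xi\chi)=0$ says that $\cL_{\xi\chi}$ is a unit of the local ring $\breve R_{\Sigma_1,\emptyset}$. It can therefore be checked on any one member of $\Pi_{\Sigma_1,\emptyset}$. We do not prove that a suitable $\xi$ always exists. The equality in (2) depends on this non-vanishing condition, while Theorem \ref{main} does not.
\item The argument uses that the $L$-value governs congruences on a unitary group. It says nothing about the other critical integers, or about representations $\pi$ that are not conjugate self-dual, both of which are covered by \cite[Conjecture 6.1]{Ber18}.
\end{enumerate}
\end{rem}

\end{document}
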